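# The Critical Ising Model in Three Dimensions Is Not Gaussian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical nearest-neighbour Ising model on $\mathbb Z^3$ is non-trivial: the normalised fourth cumulant of the block spin does not tend to zero. In particular, if the spin field has a scaling limit, then that limit is not Gaussian. No assumption on critical exponents is made. The proof couples the backbone of a random current to an independent domain, obtained by deleting double random current clusters, through the relation that the domain contains the backbone. In every dimension $d\ge3$, this coupling shows that asymptotic Gaussianity forces the covariance of the Gaussian free field. For $d\geq 4$ this identifies the scaling limit. For $d=3$ it forces independent currents to intersect, which contradicts Gaussianity.

## 1 Introduction

The critical Ising model is Gaussian at large scales for $d\ge5$, by Aizenman [1] and Fröhlich [11], and for $d=4$, by Aizenman and Duminil-Copin [3]. For $d=3$ the renormalisation group predicts a non-Gaussian limit [22], and proving this is a long-standing problem; see the survey [7]. In three dimensions it is known that the transition is continuous [4], that the bubble diagram diverges and the exponent $\eta$ is at most $1/2$ if it exists [8], and that the one-arm probability decays polynomially [23]. None of these results excludes a Gaussian limit, and we know of no earlier result that does.

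Let $\langle\cdot\rangle$ be the critical Ising state on $\mathbb Z^d$, let $\Lambda_L=[-L,L]^d\cap\mathbb Z^d$ and $M_L=\sum_{x\in\Lambda_L}\sigma_x$, and put
$$G(x,y)=\langle\sigma_x\sigma_y\rangle,\qquad \chi_L=\sum_{x\in\Lambda_L}G(0,x),\qquad g(L)=3-\frac{\langle M_L^4\rangle}{\langle M_L^2\rangle^2}.$$

**Theorem 1.1.** *For $d=3$, $\ \limsup_{L\to\infty}g(L)>0$.*

The first half of the proof works in every dimension.

**Theorem 1.2.** *Let $d\ge3$ and suppose that*
$$g(L)\to0\quad\text{as }L\to\infty.\tag{G}$$
*Then $x\mapsto n^d\chi_n^{-1}G(0,\lfloor nx\rfloor)$ converges in $L^1_{\rm loc}(\mathbb R^d)$ to $c_d|x|_2^{2-d}$, for a constant $c_d>0$.*

**Corollary 1.3.** *For $f$ continuous with compact support, let $X_L(f)=(L^d\chi_L)^{-1/2}\sum_xf(x/L)\sigma_x$.*

*(a) If $d=3$, $f\geq0$ and $f\neq0$, then $X_L(f)$ has variance of order one and a non-Gaussian subsequential limit in law.*

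*(b) If $d\ge4$, the finite-dimensional distributions of $X_L$ converge to those of a multiple of the massless Gaussian free field.*

*Proof.* In (a), $f$ is bounded below on some cube. By (2.2) and (2.3) below, the variance is of order one and the fourth cumulant is at most $-c\,g(\delta L)$ for some $c,\delta>0$. Fourth powers are uniformly integrable by Newman's inequality [17], so Theorem 1.1 applies. In (b), both (G) and asymptotic Gaussianity are proved in [1, 3, 11], and Theorem 1.2 gives the covariance. ∎

**Remark 1.4.** Theorem 1.1 concerns a sequence of scales. We do not prove that $\liminf g(L)>0$, nor that a scaling limit exists for $d=3$. Part (b) of the corollary was known in sufficiently high dimension through the lace expansion [20].

Hansen, Jiang and Klausen [13] show that the Ising couplings are product measures restricted by a compatibility relation. Each marginal is then the original measure reweighted by the probability of compatibility. Our coupling has the same form, for a new pair. The first object is the backbone $\gamma$ of a current, with its usual weight $\rho(\gamma)$. The second is the domain $D_r$ left after deleting the double random current clusters of a Poisson set of vertices, which we call *pins*. (By [13], these are the Edwards–Sokal clusters of the XOR-Ising model.) The coupling is
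$$\mathscr P[\gamma,D']\propto\rho(\gamma)\,\mathbb P[D_r=D']\,\mathbf 1[\gamma\subset D'].\tag{1.1}$$

We estimate the total mass of (1.1) through both marginals. From the side of the backbone, it is bounded below in terms of the two-point function of $D_r$. From the side of the domain, we can add further pins at smaller and smaller scales. The product form makes these new obstacles independent of the backbone, however atypical the backbone may be.

Under (G), pins act on the two-point function as a killing rate acts on a Green function. The two estimates show that a heavily pinned shell transmits almost nothing. This is a Markov property, and as in the classical theory of Gaussian fields [18] it forces a local equation for the covariance. The table summarises how pins are used.

| Pins are placed | Conclusion | Where |
|---|---|---|
| in a bounded set | they act as a killing rate | Proposition 3.1 |
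| in nested cubes | backbones need correlation around them | Proposition 4.2 |
| in a shell | $G$ has a mean value property | Proposition 4.4 |
| in a sparse array, $d=3$ | backbones hit sets of dimension below $2$ | Proposition 5.2 |

Section 2 sets up the coupling and Section 3 studies pinning under (G). Theorem 1.2 is proved in Section 4 and Theorem 1.1 in Section 5. Section 6 lists open questions. One auxiliary estimate is proved in the appendix.

## 2 Graphical representations and the pinning coupling

### 2.1 Notation and standard facts

Throughout, $d\geq3$, $\beta=\beta_c$ and $|\cdot|$ is the supremum norm. Constants $c,C>0$ may change from line to line. A *domain* is a finite set $D\subset\mathbb Z^d$ with its induced edge set $E_D$. We write $G_D$ for the two-point function in $D$ with free boundary conditions, and
$$U_D(a,b,x,y)=G_D(a,b)G_D(x,y)+G_D(a,x)G_D(b,y)+G_D(a,y)G_D(b,x)-\langle\sigma_a\sigma_b\sigma_x\sigma_y\rangle_D.$$
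Both are set to zero if an argument lies outside $D$. Without a subscript they refer to $\mathbb Z^d$, so that $g(L)\langle M_L^2\rangle^2=\sum_{\Lambda_L^4}U$. Kernels act on functions by $Gf(x)=\sum_yG(x,y)f(y)$, and $\|f\|_V=\sum_{x\in V}|f(x)|$.

By Griffiths' inequalities, $G_D$ increases with $D$. The critical Gibbs state is unique [4], so $G_D\uparrow G$, and two-point functions on tori also converge to $G$. We have $\chi_R\to\infty$ [21]. By [14], $G(0,x)$ is non-increasing in each $|x_i|$, and $G(0,y)\le G(0,x)$ if $|y|\ge d|x|$. Hence
$$G(0,x)\le C\chi_R/R^d\qquad(|x|\ge R\ge1).\tag{2.1}$$
The sliding-scale infrared bound [3, Theorem 5.6] states that
$$\chi_R\le C(R/\ell)^2\chi_\ell\qquad(1\le\ell\le R).\tag{2.2}$$
Camia, Jiang and Newman [6] proved that the absolute values of the even Ursell functions of a ferromagnet increase in each coupling. Together with Lebowitz's inequality, this gives
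$$0\le U_D\le U.\tag{2.3}$$

A *cube of side $R$* is a translate of $\{0,\dots,R-1\}^d$. It is *dyadic* if $R$ is a power of two and the translation lies in $R\mathbb Z^d$. By symmetry and (2.2), we can fix $\theta\in(0,1)$ such that
$$G\mathbf 1_Q\ge3\theta\chi_R\ \text{ on }Q,\quad\text{for every cube $Q$ of side }R.\tag{2.4}$$

### 2.2 Currents and backbones

A current $\mathbf n:E_D\to\mathbb N_0$ has weight $w(\mathbf n)=\prod_e\beta^{\mathbf n_e}/\mathbf n_e!$, and its sources $\partial\mathbf n$ are the vertices of odd degree. Let $Z(E)$ be the total weight of sourceless currents on an edge set $E$, and let $Z_D=Z(E_D)$. We use the double current measure
$$\mathbf Z_D^{A,B}[\mathcal E]=Z_D^{-2}\sum_{\partial\mathbf n_1=A,\ \partial\mathbf n_2=B}w(\mathbf n_1)w(\mathbf n_2)\,\mathbf 1[\mathbf n_1+\mathbf n_2\in\mathcal E],$$
whose total mass is $\langle\sigma_A\rangle_D\langle\sigma_B\rangle_D$. Connections refer to the support of $\mathbf n_1+\mathbf n_2$, and $\mathcal C(S)$ is the set of vertices connected to $S$. We write $xy$ for $\{x\}\triangle\{y\}$.

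The switching lemma [1, 12] says that $\mathbf Z_D^{A,B}$ and $\mathbf Z_D^{A\triangle xy,B\triangle xy}$ agree on the event $x\leftrightarrow y$. It gives
$$\mathbf Z_D^{ab,\emptyset}[a\leftrightarrow y]=G_D(a,y)G_D(y,b),\qquad U_D(a,b,x,y)=2\,\mathbf Z_D^{ab,xy}[a\leftrightarrow x].\tag{2.5}$$

For $F\subset D$, let $\alpha_D(F)=Z_FZ_{D\setminus F}/Z_D$. This is the probability that a sourceless current vanishes on the edge boundary of $F$. For $S,A,B\subset F$ and $A',B'\subset D\setminus F$, factorising the weights gives
$$\mathbf Z_D^{A\cup A',B\cup B'}[\mathcal C(S)=F]=\mathbf Z_F^{A,B}[\mathcal C(S)=F]\ \alpha_D(F)^2\,\langle\sigma_{A'}\rangle_{D\setminus F}\langle\sigma_{B'}\rangle_{D\setminus F}.\tag{2.6}$$

We recall the backbone of a current with sources $ab$ [1, 2]. Order the edges at each vertex in a translation-invariant way. Starting from $a$, traverse the first uncancelled edge carrying odd current, and cancel it along with all earlier edges at that vertex. Stop on reaching $b$. Call the walk $\gamma$ and the set of cancelled edges $\tilde\gamma$. Then
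$$G_D(a,b)=\sum_{\gamma:a\to b}\rho_D(\gamma),\qquad\rho_D(\gamma)=(\tanh\beta)^{|\gamma|}(\cosh\beta)^{|\tilde\gamma|}\,Z(E_D\setminus\tilde\gamma)/Z_D.$$
Given $\gamma$, the current off the edges of $\gamma$ has the law of a sourceless current conditioned to be even on $\tilde\gamma$. We also write $\gamma$ for its vertex set.

Adding an edge $uv$ to $E$ multiplies $Z(E)$ by $\cosh\beta\,(1+\tanh\beta\,\langle\sigma_u\sigma_v\rangle_E)$. The bracket is at least one and increases with $E$. Therefore
$$\alpha_D(F)\text{ and }\rho_D(\gamma)\text{ decrease when the graph $D$ is enlarged.}\tag{2.7}$$

### 2.3 Pinning

Let $r\ge0$ be a finitely supported function. Let $S_s$ be the set of vertices $y\in D$ at which a Poisson clock of rate $r(y)$ has rung by time $s$. Take an independent sourceless double current in $D$, and define
$$D_{sr}=D\setminus\mathcal C(S_s),\qquad T^D_r=\mathbb E\,G_{D_r}.$$
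Given $D_{sr}$, the double current inside it is again sourceless. So $(D_{sr})_{s\ge0}$ is a Markov process which, at rate $r(y)$, deletes the cluster of $y$ sampled in the current domain. By (2.6),
$$T^D_r(a,b)=\mathbb E\,\mathbf Z_D^{ab,\emptyset}[a\not\leftrightarrow S_1].$$
The process is an analogue for currents of the pinning and localisation schemes of [9, 15].

**Proposition 2.1.** *Sample $\mathcal C(y)$ under $\mathbf Z_D^{\emptyset,\emptyset}$ and let $\Delta=G_D-G_{D\setminus\mathcal C(y)}\geq0$.*

*(a) $\mathbb E\,\Delta(a,b)=G_D(a,y)G_D(y,b)$.*

*(b) We have*
$$\mathbb E[\Delta(a,x)\Delta(x,b)]=G_D(x,y)\big(G_D(a,x)G_D(y,b)+G_D(a,y)G_D(x,b)\big)-\mathbf Z_D^{ab,\emptyset}[x,y\in\mathcal C(a)],$$
*and this quantity lies between $0$ and $G_D(x,y)U_D(a,b,x,y)$.*

The non-negativity in (b) is [3, Proposition A.3].

*Proof.* We drop the subscript $D$ and write $G'=G_{D\setminus\mathcal C(y)}$. By (2.6), $\mathbb E\,G'(a,b)=\mathbf Z^{ab,\emptyset}[a\not\leftrightarrow y]$, so (a) follows from (2.5). By (2.6) and switching,
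$$\mathbb E[G'(a,x)G'(x,b)]=\mathbf Z^{ax,xb}[x\not\leftrightarrow y]=G(a,x)G(x,b)-\mathbf Z^{ab,\emptyset}[x,y\in\mathcal C(a)].$$
Expanding the product and using (a) gives the identity in (b). Finally,
$$\mathbf Z^{ab,\emptyset}[x\leftrightarrow y]=\langle\sigma_a\sigma_b\sigma_x\sigma_y\rangle G(x,y),\qquad\mathbf Z^{ab,\emptyset}[x\leftrightarrow y\not\leftrightarrow a]=\mathbb E[\mathbf 1_{x\in\mathcal C(y)}G'(a,b)]\le G(x,y)^2G(a,b).$$
The difference of the two left-hand sides is $\mathbf Z^{ab,\emptyset}[x,y\in\mathcal C(a)]$, which gives the upper bound. ∎

The next proposition estimates the backbone marginal of (1.1). In both parts, the backbone and the clusters are independent.

**Proposition 2.2.** *For every domain $D$ and $a,b,x,y\in D$:*

*(a) $\displaystyle\sum_{\gamma:a\to b}\rho_D(\gamma)\,\mathbf Z_D^{xy,\emptyset}[x\leftrightarrow\gamma]\le U_D(a,b,x,y)$. For $x=y$, the right side equals $2G_D(a,y)G_D(y,b)$.*

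*(b) $\displaystyle T^D_r(a,b)^2\le G_D(a,b)\sum_{\gamma:a\to b}\rho_D(\gamma)\,\mathbb P[\gamma\subset D_r]$.*

*Proof.* Fix $\gamma$ and let $F$ range over sets disjoint from $\gamma$. Such a set contains no edge of $\tilde\gamma$, and no edge of $\gamma$ touches it. Let $\alpha=\alpha_D(F)$, and let $\alpha'$ be the same probability for a current conditioned to be even on $\tilde\gamma$. For weights $z=z(F)$ chosen below, put
$$p_0=\sum_Fz\alpha^2,\qquad p_1=\sum_Fz\alpha\alpha',\qquad p_2=\sum_Fz\alpha'^2.$$

For (a), take $z(F)=\mathbf Z_F^{xy,\emptyset}[\mathcal C(x)=F]$ for $F\ni x,y$. The factorisation behind (2.6) gives
$$p_0=\mathbf Z_D^{xy,\emptyset}[x\not\leftrightarrow\gamma],\qquad\sum_\gamma\rho_D(\gamma)p_1=\mathbf Z_D^{ab,xy}[a\not\leftrightarrow x].$$
Likewise, $p_2$ is the mass of an event for two currents that are both even on $\tilde\gamma$. So $p_2\le\langle\sigma_x\sigma_y\rangle_{E_D\setminus\tilde\gamma}\le G_D(x,y)$. Since $2p_1\le p_0+p_2$, we get
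$$G_D(x,y)-p_0\le2\big(G_D(x,y)-p_1\big).$$
Sum against $\rho_D(\gamma)$ and use (2.5).

For (b), condition on $S=S_1$ and take $z(F)=\mathbf Z_F^{\emptyset,\emptyset}[\mathcal C(S)=F]$ for $F\supset S$. Now $p_2\le1$, so $p_1^2\le p_0=\mathbb P[\gamma\subset D_r\mid S]$. Also $T_r^D(a,b)=\mathbb E\sum_\gamma\rho_D(\gamma)p_1$. Cauchy–Schwarz in $(\gamma,S)$ finishes the proof. ∎

The following one-arm bound is proved in the appendix.

**Lemma 2.3.** *If $m\geq1$ is an integer and $D\supset\Lambda_m$, then $\mathbf Z_D^{\emptyset,\emptyset}[\mathcal C(0)\not\subset\Lambda_m]\le4d\,G(0,2me_1)$.*

## 3 Pinning an asymptotically Gaussian model

Define $\varepsilon(R)\ge0$ by
$$\varepsilon(R)^2=\chi_R^{-3}\sum_{a,b,y\in\Lambda_R}G(0,y)U(a,b,0,y).$$

**Proposition 3.1.** *Let $Q\subset\mathbb Z^d$ have diameter at most $R$, and let $0\le r\le t\chi_R^{-1}\mathbf 1_Q$. The following hold for every domain $D$, with $C_t$ depending only on $t$.*

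*(a) If $|\varphi|\le\mathbf 1_Q$ and $x\in Q$, then $G_{D_r}\varphi(x)$ has standard deviation at most $C_t\varepsilon(R)\chi_R$.*

*(b) For every $f\ge0$,*
$$\big\|G_Df-T^D_rf-G_D(r\,T^D_rf)\big\|_Q\le C_t\,\varepsilon(R)\,\|G_Df\|_{\operatorname{supp}r}.$$

*Proof.* For $s\in[0,1]$, write $G_s=G_{D_{sr}}$, $T_s=\mathbb EG_s$ and $\varepsilon=\varepsilon(R)$. By Proposition 2.1(a),
$$G_s\varphi(x)=G_D\varphi(x)-\int_0^sG_u(rG_u\varphi)(x)\,du+\mathcal M_s$$
with $\mathcal M$ a martingale. By Proposition 2.1(b) and (2.3),
$$\mathbb E\mathcal M_s^2\le t\chi_R^{-1}\sum_{a,b,y\in Q}G(x,y)U(a,b,x,y)\le t\varepsilon^2\chi_R^2.$$

Let $N_s$ be the largest standard deviation of $G_s\varphi(x)$ over $x$ and $\varphi$ as in (a). Split
$$G_u(rG_u\varphi)=G_u\big(r(G_u-T_u)\varphi\big)+G_u(rT_u\varphi).$$
Since $G_u\le G$, the first term has $L^2(\mathbb P)$ norm at most $tN_u$. The function $rT_u\varphi$ is deterministic and bounded by $t\mathbf 1_Q$, so the second term has standard deviation at most $tN_u$. Thus $N_s\le\sqrt t\,\varepsilon\chi_R+2t\int_0^sN_u\,du$, and Grönwall's lemma gives (a).

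For (b), let $|\varphi|\le\mathbf 1_Q$. We have
$$\frac d{ds}\sum_x\varphi(x)T_sf(x)=-\mathbb E\sum_yG_s\varphi(y)\,r(y)\,G_sf(y).$$
By (a) and $G_sf\le G_Df$, replacing $G_s\varphi$ by $T_s\varphi$ costs at most $C_t\varepsilon\|G_Df\|_{\operatorname{supp}r}$. So $\frac d{ds}T_sf=-T_s(rT_sf)$, up to an error of this size in $\|\cdot\|_Q$. Put $E_sf=T_sf+sG_D(rT_sf)-G_Df$. Then $E_0=0$ and
$$\Big\|\frac d{ds}E_sf+E_s(rT_sf)\Big\|_Q\le C_t\varepsilon\|G_Df\|_{\operatorname{supp}r}.$$
Applying this to $f=\mathbf 1_{\{x\}}$ with $x\in Q$, Grönwall's lemma shows that $E_s$ has norm at most $C_t\varepsilon\chi_R$ on $\ell^1(Q)$. For general $f\geq0$ it follows that $\|E_s(rT_sf)\|_Q\le C_t\varepsilon\|G_Df\|_{\operatorname{supp}r}$. Integrating in $s$ gives (b). ∎

Suppose $r=\lambda\mathbf 1_{V'}$ with $V'\subset V\subset Q$. Summing (b) over $V$ shows that pins attenuate correlations:
$$\lambda\,\big(\min_{V'}G_D\mathbf 1_V\big)\,\|T^D_rf\|_{V'}\le\big(1+C_t\varepsilon(R)\big)\|G_Df\|_V.\tag{3.1}$$

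**From here until the end of Section 5 we assume (G).** Call $R\geq 1$ *$K$-regular* if $\chi_\ell\le K(\ell/R)\chi_R$ for all $1\le\ell\le R$. Call $R$ *good* if it is a power of two and $\chi_\ell/\ell\le\chi_R/R$ for all powers of two $\ell\le R$. Good scales are $2$-regular.

**Lemma 3.2.** *(a) For fixed $K$, $\varepsilon(R)\to0$ as $R\to\infty$ through $K$-regular scales.*

*(b) For each $\eta\in(0,1)$ there is $\kappa(\eta)\in(0,1)$ with the following property. Let $Q$ be a cube of good side $R$, and let $W\subset Q$ satisfy $|W|\le\kappa(\eta)|Q|$. Then $G\mathbf 1_W\le\theta\chi_R$. If moreover $W\subset V\subset Q$ and $G_D\mathbf 1_V\ge\theta\chi_R$ on $V$, then*
$$\|G_Df\|_W\le\eta\|G_Df\|_V\quad\text{for all }f\ge0.$$

*Proof.* (a) Let $1\le\ell\le R$. For $|y|\le\ell$, use $U(a,b,0,y)\le2G(0,a)G(y,b)$, which follows from (2.5). For $|y|>\ell$, use (2.1) and the bound $\sum_{a,b,y\in\Lambda_R}U(a,b,0,y)\le Cg(2R)R^d\chi_R^2$, which follows from translation invariance and (2.2). This gives
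$$\varepsilon(R)^2\le CK(\ell/R)\big(1+(R/\ell)^dg(2R)\big).$$
Let $R\to\infty$ with $\ell/R$ fixed, and then let $\ell/R\to0$.

(b) If $W\neq\emptyset$, then (2.1) at distance $|W|^{1/d}$ gives $G\mathbf 1_W\le C\kappa^{1/d}\chi_R$. This proves the first claim for small $\kappa$. Now take $r=t\chi_R^{-1}\mathbf 1_V$. If $C_t\varepsilon(R)\le1$, then (3.1) gives $\|T^D_rf\|_V\le2(\theta t)^{-1}\|G_Df\|_V$. Summing Proposition 3.1(b) over $W$ gives
$$\|G_Df\|_W\le\Big(\frac2{\theta t}+\frac{2C\kappa^{1/d}}\theta+C_t\varepsilon(R)\Big)\|G_Df\|_V.$$
Choose $t$, then $R_\eta$, then $\kappa$, so that each term is at most $\eta/3$ for good $R\ge R_\eta$. Require also $\kappa R_\eta^d<1$, so that $W=\emptyset$ when $R<R_\eta$. ∎

## 4 Gaussianity implies the free field

### 4.1 Marked backbones

A *marked family* consists of a domain $D^*$, a function $f\ge0$, and, for each backbone $\gamma:a\to b$ in $D^*$, a weight $0\le\mu(\gamma)\le f(a)f(b)\rho_{D^*}(\gamma)$ and a set of vertices of $\gamma$ called its *marks*. For $D\subset D^*$, let
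$$\nu_D(x)=\sum_\gamma\mu(\gamma)\,\mathbf 1[\gamma\subset D,\ x\text{ is a mark of }\gamma].$$
This is the factor by which (1.1) reweights the domain when only backbones marked at $x$ are kept. We impose two conditions.

- **(M1)** Each backbone has at most $R$ marks in any cube of side $R$.
- **(M2)** $\nu_{D^*}\le1$.

By (2.7) and Proposition 2.2(a), for $y\in D\subset D^*$,
$$\sum_{\gamma\subset D}\mu(\gamma)\,\mathbf Z_D^{\emptyset,\emptyset}[y\leftrightarrow\gamma]\le2\,G_Df(y)^2.\tag{4.1}$$

We shall bound $\nu_D$ by pinning at successively smaller scales. This requires the domain to look like the full lattice at the scale being pinned. Let $Q_R(y)$ be the dyadic cube of side $R$ containing $y$, and define the *defect*
$$\delta_R(D,y)=\chi_R^{-1}\,(G-G_D)\mathbf 1_{Q_R(y)}(y).$$

**Lemma 4.1.** *(a) If $s>1$ and $\chi_R\ge s^3\chi_1$, there is a good $R'$ with*
$$\chi_{R'}\le s^{-3}\chi_R\qquad\text{and}\qquad R'/\chi_{R'}\le Cs^{3/2}R/\chi_R.$$

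*(b) Let $R$ be $K$-regular, and let $r\le s/\chi_R$ be supported within distance $R$ of $y$. For every power of two $\ell\le R$,*
$$\mathbb E\,\delta_\ell(D_r,y)-\delta_\ell(D,y)\le C_K\,s\,(\chi_\ell/\chi_R)^{1/2}.$$

*Proof.* (a) Let $\ell$ be the largest power of two with $\chi_\ell\le s^{-3}\chi_R$. By (2.2), $\chi_\ell\ge cs^{-3}\chi_R$ and $\ell\le Cs^{-3/2}R$. Take $R'$ to maximise $\chi_{R'}/R'$ among powers of two $R'\le\ell$.

(b) By Proposition 2.1(a), the left side is at most
$$\frac s{\chi_R\chi_\ell}\sum_{|u-y|\le R}G(y,u)\,G\mathbf 1_{Q_\ell(y)}(u).$$
Vertices with $|u-y|\le2\ell$ contribute at most $C\chi_\ell^2$ to the sum. For a power of two $L\in[2\ell,R]$, those with $L<|u-y|\le2L$ contribute at most
$$C\chi_L^2(\ell/L)^d\le C\chi_\ell^{3/2}\chi_L^{1/2},$$
by (2.1), (2.2) and $d\ge3$. By regularity, the sum over $L$ is at most $C_K\chi_\ell^{3/2}\chi_R^{1/2}$. ∎

Put $\kappa_0=\kappa(1/2)$ and $\iota=\theta\kappa_0$. Let $t\ge4$ be a large constant, fixed in the next proof. Let $R_*\ge t^3$ be such that $C_t\varepsilon(R)\le1$ for all good $R\ge R_*$. Such an $R$ has $\chi_R\ge R\chi_1$, so Lemma 4.1(a) with $s=t$ assigns it a good *successor* $R'<R$. For good $R$, define recursively
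$$I_R(D,x)=\operatorname*{avg}_{Q_R(x)}\delta_R(D,\cdot)+\begin{cases}\delta_R(D,x),&R<R_*,\\[2pt] \operatorname*{avg}\limits_{Q_{R'}(x)}\delta_R(D,\cdot)+2I_{R'}(D,x),&R\ge R_*.\end{cases}$$
Call $x$ *$R$-sheltered in $D$* if $I_R(D,x)\le\iota$.

Along successors, $\chi^{1/2}$ decreases by a factor of at least $8$. Suppose that $r$ and $R$ are as in Lemma 4.1(b) for all $y\in Q_{\ell}(x)$, where $\ell\le R$ is good. Summing a geometric series gives
$$\mathbb E\,I_\ell(D_r,x)-I_\ell(D,x)\le C_K\,s\,(\chi_\ell/\chi_R)^{1/2},\tag{4.2}$$
with $C_K$ independent of $t$ and $R_*$.

**Proposition 4.2.** *For a suitable $t$, there is $\Theta<\infty$ such that the following holds for every marked family, every $D\subset D^*$ and every dyadic cube $Q$ of good side $R$. With $V=\{y\in Q:\delta_R(D,y)\le\theta\}$,*
$$\sum_{\substack{x\in Q\\R\text{-sheltered in }D}}\nu_D(x)\le\Theta\,(R/\chi_R)^{1/2}\,\|G_Df\|_V.$$

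*Proof.* We use induction on $R$. Let $Y$ denote the left side, and write $h=G_Df$ and $H=(R/\chi_R)^{1/2}\|h\|_V$. Constants $C$ in this proof do not depend on $t$, $R_*$ or $\Theta$.

Suppose $R<R_*$. Sheltered vertices lie in $V$, and (M2) and (4.1) give $\nu_D(x)\le\min(1,2h(x)^2)\le2h(x)$. So $\Theta\ge2\chi_{R_*}^{1/2}$ suffices.

Now let $R\ge R_*$. Since $Y\le|Q|$, we may assume $H\le|Q|/\Theta$. We may also assume that $Q$ contains a sheltered vertex. Markov's inequality then gives $|Q\setminus V|\le\kappa_0|Q|$. By (2.4) and Lemma 3.2(b),
$$G_D\mathbf 1_V\ge\theta\chi_R\quad\text{on }V.\tag{4.3}$$

*The pins.* Let $\kappa_1=\kappa(1/t)$, and let $W$ be the set of $y\in V$ with $h(y)>\|h\|_V/(\kappa_1|Q|)$. Then $|W|\le\kappa_1|Q|$. Put
$$r=t\chi_R^{-1}\mathbf 1_{V\setminus W},\qquad D'=D_r,\qquad h'=G_{D'}f\le h.$$
Lemma 3.2(b) on $W$, and (3.1) on $V\setminus W$, give
$$\mathbb E\|h'\|_V\le Ct^{-1}\|h\|_V.\tag{4.4}$$

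*The marks lost.* By a union bound over the pins, (M1) and (4.1),
$$\mathbb E\sum_{x\in Q}(\nu_D-\nu_{D'})(x)\le\frac{2tR}{\chi_R}\sum_{y\in V\setminus W}h(y)^2\le\frac{2t}{\kappa_1}\frac{H^2}{|Q|}\le\frac{2t}{\kappa_1\Theta}H.\tag{4.5}$$

*Shelter persists.* Let $x\in Q$ be $R$-sheltered in $D$, so that $I_{R'}(D,x)\le\iota/2$. By (4.2), the non-negative increment $I_{R'}(D',x)-I_{R'}(D,x)$ has mean at most $Ct^{-1/2}$. This is at most $\iota/4$ for large $t$. So $x$ is $R'$-sheltered in $D'$ with probability at least $1/2$. Let $\mathcal X$ be the set of $x\in Q$ sheltered in both senses. Then (4.5) yields
$$\frac Y2\le\frac{2t}{\kappa_1\Theta}H+\mathbb E\sum_{x\in\mathcal X}\nu_{D'}(x).\tag{4.6}$$

*The next scale.* Let $Q'\subset Q$ be a dyadic cube of side $R'$ that meets $\mathcal X$, and let $V'=\{y\in Q':\delta_{R'}(D',y)\le\theta\}$. Shelter in $D'$ gives (4.3) for $D',V',R'$. Shelter in $D$ gives $|Q'\setminus V|\le\kappa_0|Q'|$. Hence Lemma 3.2(b) gives $\|h'\|_{V'}\le2\|h'\|_{V'\cap V}$. We apply the induction hypothesis to each such $Q'$, and then use (4.4) and Lemma 4.1(a):
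$$\mathbb E\sum_{x\in\mathcal X}\nu_{D'}(x)\le2\Theta\,(R'/\chi_{R'})^{1/2}\,\mathbb E\|h'\|_V\le C\Theta\,t^{3/4-1}H.$$
Fix $t$ so that also $Ct^{-1/4}\le1/4$. Then take $\Theta$ large enough that $2t/(\kappa_1\Theta)\le\Theta/4$. Now (4.6) gives $Y\le\Theta H$. ∎

### 4.2 Regularity and the mean value property

Given $n$ positive integers $i<|b-a|$, mark the first vertex of $\gamma:a\to b$ at each distance $i$ from $a$. These marks exist because the interaction is nearest-neighbour, and they satisfy (M1).

To check (M2), note that the backbones in $\Lambda_M$ which begin with a given segment $\gamma_1:a\to x$ have total weight
$$\rho_{\Lambda_M}(\gamma_1)\,\langle\sigma_x\sigma_b\rangle_{E_{\Lambda_M}\setminus\tilde\gamma_1}.$$
Both factors converge monotonically as $M\to\infty$, to translation-invariant limits. Only finitely many segments determine the marks. Hence, if $a$ ranges over a finite set and $b-a$ lies in a finite set $B$, then for all large $M$ and all $x$,
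$$\sum_\gamma\rho_{\Lambda_M}(\gamma)\,\mathbf 1[x\text{ is a mark of }\gamma]\le2n\sum_{z\in B}G(0,z).\tag{4.7}$$
Below, $D^*=\Lambda_M$, and $M$ is taken large after all other parameters have been fixed.

**Proposition 4.3.** *There is $K$ such that every $R\geq1$ is $K$-regular. In particular, $\varepsilon(R)\to0$.*

*Proof.* Let $R$ be good and let $n\ge R$ be an integer. Take the backbones with $a\in\Lambda_n$ and $n<|b-a|\le2n$, marked at distances $1,\dots,n$. Put
$$\omega=2n(\chi_{2n}-\chi_n),\qquad\mu=\rho_{D^*}/\omega,\qquad f=\omega^{-1/2}\mathbf 1_{\Lambda_{3n}}.$$
By (4.7), this is a marked family, and $\sum_x\nu_{D^*}(x)\ge cn^d$. All marks lie in $\Lambda_{2n}$, and all are $R$-sheltered in $D^*$ for large $M$. Summing Proposition 4.2 over cubes gives
$$cn^d\le C(R/\chi_R)^{1/2}\,n^d\chi_n\,\omega^{-1/2}.$$
Therefore
$$\frac1{\chi_n}-\frac1{\chi_{2n}}\le\frac{CR}{n\chi_R}.$$
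Sum this over $n,2n,4n,\dots$ and use $\chi_\infty=\infty$. We get $\chi_n/n\ge c\chi_R/R$. The maximiser of $\chi_R/R$ over powers of two $R\le n$ is good, which proves the claim. ∎

**Proposition 4.4.** *Let $u_m$ be the uniform probability on $\Lambda_{m/d}$, and let $L\ge8$ and $\eta>0$. For all large integers $m$, there is $\psi\ge0$ supported on $A=\Lambda_{7m}\setminus\Lambda_{2m}$ such that*
$$\|\psi\|_A\le C_0,\qquad\|Gu_m-G\psi\|_{\Lambda_{Lm}\setminus\Lambda_{7m}}\le\eta\chi_m.$$
*The constant $C_0$ does not depend on $L$, $\eta$ or $m$.*

*Proof.* Let $Q=\Lambda_{Lm}$ and $B=Q\setminus\Lambda_{7m}$. For a large constant $s$, let $r=s\chi_m^{-1}\mathbf 1_A$ and $T=T^{D^*}_r$. By (2.4), $G_{D^*}\mathbf 1_A\ge\theta\chi_m$ on $A$. So for large $m$, (3.1) gives
$$\|Tf\|_A\le2(\theta s)^{-1}\|Gf\|_A\qquad(f\ge0).\tag{4.8}$$
Hence $\psi=rTu_m$ has mass at most $C_0$. By Proposition 3.1(b), it remains to show that $\tau=\chi_m^{-1}\|Tu_m\|_B$ is small when $s$ is large. Constants may now depend on $L$.

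Take the backbones from $\Lambda_{m/d}$ to $B$, marked at distances $4m+1,\dots,5m$. Put
$$\omega=2m\chi_{2Lm},\qquad\mu=\rho_{D^*}/\omega,\qquad f=\omega^{-1/2}\mathbf 1_Q.$$
This is a marked family, and its marks lie in $\Lambda_{6m}\setminus\Lambda_{3m}$. Let $D'=(D^*)_r$.

From the side of the backbone, Proposition 2.2(b) and Cauchy–Schwarz over the endpoints give
$$\mathbb E\sum_x\nu_{D'}(x)\ge c\,\tau^2m^d.$$

From the side of the domain, Lemma 4.1(a) provides a good $\ell\le m$ with $\chi_\ell\le s^{-3}\chi_m$ and $\ell/\chi_\ell\le Cs^{3/2}m/\chi_m$. Dyadic cubes of side $\ell$ that contain marks lie in $A$. By (4.2) with $R=14m$, each of their vertices fails to be $\ell$-sheltered in $D'$ with probability at most $Cs^{-1/2}$. Thus (M2), Proposition 4.2 and (4.8) give
$$\mathbb E\sum_x\nu_{D'}(x)\le Cs^{-1/2}m^d+\Theta(\ell/\chi_\ell)^{1/2}\|Tf\|_A\le Cs^{-1/4}m^d.$$
Hence $\tau^2\le Cs^{-1/4}$. ∎

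### 4.3 Proof of Theorem 1.2

Let $\pi_n$ be the measure with mass $\chi_n^{-1}G(0,x)$ at each point $x/n$, and let $B_s=[-s,s]^d$. By (2.2), the sequence $(\pi_n)$ is vaguely precompact. Let $\pi$ be a subsequential limit. By (2.1), it has a locally bounded density off the origin. By Proposition 4.3, it has no atom at the origin. Moreover, $\pi(B_1)=1$ and
$$c\,L'/L\le\pi(B_{L'})/\pi(B_L)\le C(L'/L)^2\qquad(0<L\le L').\tag{4.9}$$

Fix $s>0$ and apply Proposition 4.4 with $m=\lfloor sn\rfloor$, letting $L\to\infty$ and $\eta\to0$ slowly with $n$. By compactness we obtain a measure $\psi_s$ of mass at most $C_0$ on $\{2s\le|x|\le7s\}$ with the following property. For every $\varphi\in C_c^\infty(\mathbb R^d\setminus B_{7s})$,
$$\int\Phi\,d\psi_s=\int\Phi\,d\bar u_s,\qquad\text{where }\Phi(x)=\int\varphi(x+y)\,d\pi(y)$$
and $\bar u_s$ is the uniform probability on $B_{s/d}$. By averaging, we may take $\psi_s$ to be invariant under the symmetries of the cube.

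For fixed $\varphi\in C_c^\infty(\mathbb R^d\setminus\{0\})$ and $s\to0$, Taylor expansion gives
$$\big(1-\psi_s(\mathbb R^d)\big)\int\varphi\,d\pi=\frac{v_s}{2d}\int\Delta\varphi\,d\pi+O(s^3),\qquad v_s=\int|x|_2^2\,d(\psi_s-\bar u_s).$$
Choosing one $\varphi$ with $\int\varphi\,d\pi>0$ shows that $\psi_s(\mathbb R^d)=1+O(s^2)$. Hence $s^2\le v_s\le Cs^2$ for small $s$. Dividing by $v_s$ and passing to a subsequence, we find that $\Delta\pi=\lambda\pi$ off the origin, for a constant $\lambda$.

By (4.9), we can choose $\varphi\ge0$, equal to one on a wide annulus, such that $\int\varphi(x/L)\,d\pi\ge c\,\pi(B_L)$ for all $L$. Testing the equation against $\varphi(\cdot/L)$ gives $|\lambda|\le CL^{-2}$, so $\lambda=0$.

A non-negative harmonic function on $\mathbb R^d\setminus\{0\}$ has the form $c'|x|_2^{2-d}+c''$. Here $c''=0$ by (4.9), and $\pi(B_1)=1$ determines $c'$. So the whole sequence $(\pi_n)$ converges.

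Monotonicity of $G$ in each coordinate upgrades this to pointwise convergence off the coordinate hyperplanes. Scheffé's lemma then gives convergence in $L^1_{\rm loc}$. ∎

## 5 The three-dimensional model

Let $d=3$, and continue to assume (G). We construct sets of dimension at most $8/5$ whose removal screens the two-point function. Backbones must hit these sets, and are therefore large enough to be hit by an independent cluster.

### 5.1 Comparison with Brownian motion

At scale $n$, we identify the vertex $x$ with the point $x/n$, and functions on $\mathbb Z^3$ with step functions on $\mathbb R^3$. Let $\mathcal N$ be the Green operator of Brownian motion, and let $\mathcal N_{\mathsf r}$ be that of Brownian motion killed at rate $\mathsf r$. By Theorem 1.2, there is $c_*>0$ such that $G/(c_*\chi_n)$ approximates $\mathcal N$. Write
$$\mathsf G_D=\frac{G_D}{c_*\chi_n},\qquad\mathsf T^D_{\mathsf r}=\frac{T^D_r}{c_*\chi_n},\qquad\text{where }r=\frac{\mathsf r}{c_*\chi_n}.$$

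Fix $L,\delta>0$. In the next lemma, $\varphi$ and $\mathsf r$ take values in $[0,L]$ and are supported in $B_L$. The errors $o(1)$ tend to zero as $n\to\infty$, uniformly on $B_L$, uniformly in $\varphi$, $\mathsf r$ and $\Gamma$, and uniformly in $M\ge M(n)$.

**Lemma 5.1.** *Let $D=\Lambda_M\setminus\Gamma$, where $\Gamma\subset B_L$.*

*(a) $\mathsf G_D\varphi=\mathsf T^D_{\mathsf r}\varphi+\mathsf T^D_{\mathsf r}(\mathsf r\,\mathsf G_D\varphi)+o(1)$.*

*(b) If $\operatorname{supp}\mathsf r$ is at distance at least $\delta$ from $\Gamma$, then $\mathsf T^D_{\mathsf r}\varphi\le\mathcal N_{\mathsf r}\varphi+o(1)$.*

*(c) If $\operatorname{supp}\mathsf r$ is at distance at least $\delta$ from $\mathbb Z^3\setminus\Gamma$, then $\mathsf G_D\varphi\le\mathcal N_{\mathsf r}\varphi+o(1)$.*

*Proof.* For (a), apply Proposition 3.1(b) with $f=\mathbf 1_{\{x\}}$ and pair the result with $\varphi$. This also works for signed $\varphi$.

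Now apply (a) in $\Lambda_M$ to the discretisation of $\varphi_1=\varphi-\mathsf r\mathcal N_{\mathsf r}\varphi$. The resolvent identity gives $\mathcal N\varphi_1=\mathcal N_{\mathsf r}\varphi$. Hence
$$\mathsf T^{\Lambda_M}_{\mathsf r}\varphi=\mathcal N_{\mathsf r}\varphi+o(1).\tag{5.1}$$

Pin in $\Lambda_M$, and let $\mathcal E$ be the event that the cluster of each pin stays within lattice distance $\delta n/2$ of that pin. Condition on the double current, and apply Jensen's inequality, Lemma 2.3 and (2.1). This gives
$$\mathbb P[\mathcal E]\ge\exp\Big(-C\chi_n(\delta n)^{-3}\sum_yr(y)\Big)\ge c(L,\delta)>0.$$
Fix $x\in B_L$. By Proposition 3.1(a) and (5.1), with probability $1-o(1)$ the deleted set $F$ satisfies
$$\mathsf G_{\Lambda_M\setminus F}\varphi(x)=\mathcal N_{\mathsf r}\varphi(x)+o(1).\tag{5.2}$$

In case (c), $F\subset\Gamma$ on $\mathcal E$. Choose an outcome in $\mathcal E$ that satisfies (5.2), and use $\mathsf G_D\le\mathsf G_{\Lambda_M\setminus F}$.

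In case (b), $F\subset D$ on $\mathcal E$. By (2.6) and (2.7), each $F\subset D$ is at least as likely to be the deleted set when pinning in $D$ as when pinning in $\Lambda_M$. So Proposition 3.1(a), applied in $D$, gives
$$\mathsf G_{D\setminus F}\varphi(x)=\mathsf T^D_{\mathsf r}\varphi(x)+o(1)$$
on $\mathcal E$, outside an event of probability $o(1)$. Choose an outcome that satisfies both this and (5.2), and use $\mathsf G_{D\setminus F}\le\mathsf G_{\Lambda_M\setminus F}$. ∎

### 5.2 Opaque sets of small dimension

We iterate the "crushed ice" effect [19]: many small absorbers of negligible total volume can kill Brownian motion. For a large integer $J$, let $\mathcal V=J\mathbb Z^3\cap B_{2J^2-J}$. Given an integer $n_0$, put
$$n_k=J^{2k}n_0,\qquad\Gamma_0=\Lambda_{2n_0},\qquad\Gamma_{k+1}=\bigcup_{v\in\mathcal V}(\Gamma_k+n_kv)\subset\Lambda_{2n_{k+1}}.$$
Write $G_{\Gamma^c}=\lim_MG_{\Lambda_M\setminus\Gamma}$.

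**Proposition 5.2.** *There is $\eta\in(0,1/2]$ such that, for all large $J$, all $n_0\geq n_0(J)$ and all $k\ge1$,*
$$G_{\Gamma_k^c}\mathbf 1_{\Lambda_{4n_k}}\le\eta\,c_*\chi_{n_k}\quad\text{on }\Lambda_{n_k}.\tag{5.3}$$

*Proof.* Let $\varphi=J^{-4}\mathbf 1_{B_{4J^2}}$. Then $\mathcal N\varphi\le C_1$, with $C_1$ independent of $J$. We first fix the constants using two estimates for Brownian motion.

*A shell.* Let $A=B_4\setminus B_3$ and $\mathsf r=t\mathbf 1_{v+A}$. Stopping at the exit from $v+B_4$ gives
$$\mathcal N_{\mathsf r}\varphi\le CJ^{-4}+Ce^{-c\sqrt t}\quad\text{on }v+B_1.$$
Indeed, crossing $A$ takes at least the time needed to move a distance $1/2$. Fix $t\geq1$ large and put $\eta=1/(2t)$. Then this bound is at most $\eta/10$ for large $J$.

*An array.* Fix $N$ with $2^{-N}(C_1+1)\le\eta/2$, and let $s_j=J^2\big(\tfrac32-\tfrac j{2N}\big)$ for $0\le j\le N$. Let
$$P=B_1\setminus\bigcup_{v\in\mathcal V}J^{-2}(v+B_3),$$
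which has volume at least one for large $J$. Let $\mathsf r_j$ be the indicator of the union of the sets $v+P$ over those $v\in\mathcal V$ with $v+B_4\subset B_{s_j}$. We claim that, for large $J$ and $j<N$,
$$\mathcal N_{\mathsf r_j}\varphi\le\eta/10\quad\text{on }B_{s_{j+1}}.\tag{5.4}$$

To see this, run Brownian motion for time $J^{7/2}$. With probability tending to one, it moves less than $J^2/(4N)$. In each time interval of length $J^2$, it has conditional probability at least $c/J$ of reaching the nearest cube $v+B_1$ and being killed there. There are $\lfloor J^{3/2}\rfloor$ such intervals, so it survives with probability tending to zero. The time before $J^{7/2}$ contributes at most $J^{-1/2}$ to $\mathcal N_{\mathsf r_j}\varphi$. The remaining time contributes at most $C_1$ times the survival probability. This proves (5.4).

*Reduction.* Fix $J$. To prove (5.3) for $k+1$, work at scale $n=n_k$ with $D=\Lambda_M\setminus\Gamma_{k+1}$ and $h=\mathsf G_D\varphi$. All errors $o(1)$ below are uniform in $k$ as $n_0\to\infty$. Theorem 1.2 gives $\chi_{n_{k+1}}/\chi_{n_k}=J^4+o(1)$. So it suffices to prove that $h\le\frac9{10}\eta+o(1)$ on $B_{J^2}$, and then to let $M\to\infty$.

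*First step.* For $k=0$, the support of $\mathsf r_{N-1}$ lies well inside $\Gamma_1$. The bound follows from Lemma 5.1(c) and (5.4).

*Induction step.* Let $k\ge1$ and assume (5.3) for $k$. Each shell $v+A$ is at distance at least one from $\Gamma_{k+1}$. Apply Lemma 5.1(a) with $\mathsf r=t\mathbf 1_{v+A}$. Bound its first term by Lemma 5.1(b). Bound its second term using $\mathsf T^D_{\mathsf r}\le\mathsf G_{(\Gamma_k+nv)^c}$ and (5.3). Since $t\eta=1/2$, we obtain
$$\sup_{v+B_1}h\le\frac\eta{10}+\frac12\sup_{v+A}h+o(1).\tag{5.5}$$

Next, the support of $\mathsf r_j$ is at distance at least $J^{-2}$ from $\Gamma_{k+1}$, by the definition of $P$. Apply Lemma 5.1(a) with $\mathsf r_j$, and bound both terms by Lemma 5.1(b). Since $\mathcal N_{\mathsf r_j}\mathsf r_j\le1$, (5.4) gives
$$\sup_{B_{s_{j+1}}}h\le\frac\eta{10}+\sup_{\operatorname{supp}\mathsf r_j}h+o(1).$$
Combining this with (5.5), we get
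$$\sup_{B_{s_{j+1}}}h\le\frac\eta5+\frac12\sup_{B_{s_j}}h+o(1).$$
Starting from $h\le C_1+o(1)$ and iterating $N$ times gives $h\le\frac9{10}\eta+o(1)$ on $B_{s_N}=B_{J^2}$. ∎

### 5.3 Proof of Theorem 1.1

Since $g\geq0$, it suffices to derive a contradiction from (G). Fix $J$ and $n_0$ as in Proposition 5.2, with $(4J)^3\le J^{16/5}$. Let $R=n_k$ with $k$ large, let $\Gamma=\Gamma_k$, and let $D=\Lambda_M$ with $M$ large. Constants below do not depend on $k$. Sums over $\gamma$ range over the backbones in $D$ with both endpoints in $\Lambda_{5R}$.

*Backbones hit translates of $\Gamma$.* We have $\mathcal N\mathbf 1_{B_4}\ge1$ on $B_1$. So (5.3) gives
$$\|(G-G_{\Gamma^c})\mathbf 1_{\Lambda_{4R}}\|_{\Lambda_R}\ge cR^3\chi_R.$$
By (2.7), $G_D-G_{D\setminus\Gamma}$ is at most the weight of the backbones that meet $\Gamma$. The same applies to translates of $\Gamma$. Hence, for every $v\in\Lambda_R$,
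$$\sum_\gamma\rho_D(\gamma)\,\mathbf 1[\gamma\cap(\Gamma+v)\ne\emptyset]\ge cR^3\chi_R.\tag{5.6}$$

*Backbones are large.* For $j\le k$, the set $\Gamma$ is a union of at most $(R/n_j)^{8/5}$ translates of $\Gamma_j$. So for $1\le\ell\le R$, it is covered by $C(R/\ell)^{8/5}$ cubes of side $\ell$. Consequently, a given cube of any side $\ell$ meets $\Gamma+v$ for at most a fraction $C(\ell/R)^{7/5}$ of the $v\in\Lambda_R$.

Let $\mathfrak c(\gamma)$ be the minimum of $\sum_i(\ell_i/R)^{7/5}$ over covers of $\gamma\cap\Lambda_{3R}$ by dyadic cubes of sides $\ell_i$. Averaging (5.6) over $v$ gives
$$\sum_\gamma\rho_D(\gamma)\,\mathfrak c(\gamma)\ge cR^3\chi_R.\tag{5.7}$$

*Large sets are hit by clusters.* Fix $\gamma$. Frostman's lemma, in its max-flow min-cut form [16, Chapter 4], gives a measure $m$ on $\gamma\cap\Lambda_{3R}$ of total mass $\mathfrak c(\gamma)$, such that $m(Q)\le(\ell/R)^{7/5}$ for each dyadic cube $Q$ of side $\ell$.

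By Theorem 1.2, $\chi_{2n}/\chi_n\to4$. Hence $\chi_\ell\le C(\ell/R)^{7/4}\chi_R$ for $1\le\ell\le8R$. Since $\frac75+\frac74>3$, (2.1) gives, for $u\in\Lambda_{3R}$,
$$\sum_{u'}G(u,u')m(u')\le C\sum_{\ell=2^i\le8R}(\ell/R)^{7/5}\frac{\chi_\ell}{\ell^3}\le C\frac{\chi_R}{R^3}.$$
Let $X=m(\mathcal C(x))$. By (2.5) and the non-negativity in Proposition 2.1(b),
$$\sum_{x,y\in\Lambda_{5R}}\mathbf Z_D^{xy,\emptyset}[X]\ge c\,\mathfrak c(\gamma)\chi_R^2,\qquad\sum_{x,y\in\Lambda_{5R}}\mathbf Z_D^{xy,\emptyset}[X^2]\le C\,\mathfrak c(\gamma)\frac{\chi_R^3}{R^3}.$$
Cauchy–Schwarz yields
$$\sum_{x,y\in\Lambda_{5R}}\mathbf Z_D^{xy,\emptyset}[x\leftrightarrow\gamma]\ge c\,\mathfrak c(\gamma)R^3\chi_R.$$

*Conclusion.* Sum the last inequality against $\rho_D(\gamma)$. By Proposition 2.2(a), (2.3) and (5.7),
$$\sum_{\Lambda_{5R}^4}U\ge c\,(R^3\chi_R)^2.$$
Since $\langle M_{5R}^2\rangle\le CR^3\chi_R$, we get $g(5n_k)\ge c$ for all large $k$. This contradicts (G). ∎

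## 6 Open questions

Proposition 4.2 uses (G) at all large scales below the one under study. This is why we obtain only a sequence of non-Gaussian scales.

**Question 6.1.** Is $\liminf_{L\to\infty}g(L)>0$ for $d=3$?

Theorem 1.2 determines $G$ only up to a slowly varying factor.

**Question 6.2.** For the nearest-neighbour model in $d=4$, does $|x|_2^2\,G(0,x)$ converge to a positive constant?

## Appendix: Proof of Lemma 2.3

We use the reflected currents of [5, 8]. Related one-arm estimates appear in [10].

Let $\mathbb T$ be a torus of large even period, and let $\vartheta$ be the reflection in the plane $x_1=m$. Let $\mathbb H$ be its fixed set, and let $\mathbb L$ be the closed half of $\mathbb T$ containing the origin. Replace each edge inside $\mathbb H$ by two parallel edges with coupling $\beta/2$, one assigned to each half.

The restrictions of a sourceless current to the two halves have a common source set $\xi\subset\mathbb H$. Given $\xi$, they are independent and, after reflection, identically distributed. Their sum after reflection is the *folded current* on $\mathbb L$.

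Let $F$ range over the subsets of $\mathbb L\setminus\mathbb H$ containing $0$, and put $z(F)=\mathbf Z_F^{\emptyset,\emptyset}[\mathcal C(0)=F]$. Given $\xi$, the current in $\mathbb L$ vanishes on the edge boundary of $F$ with probability $\alpha_{\mathbb L}(F)\zeta_F$, where
$$\zeta_F=\langle\sigma_\xi\rangle_{\mathbb L\setminus F}/\langle\sigma_\xi\rangle_{\mathbb L}\in[0,1].$$
In particular, $\alpha_{\mathbb T}(F)=\alpha_{\mathbb L}(F)\,\mathbb E\zeta_F$.

Switch the two halves along a path from $0$ to $\mathbb H$, chosen as a function of the folded current. This shows that sourceless currents for which such a path exists have the same total weight as currents with sources $\{0,\vartheta0\}$. Therefore
$$\sum_Fz(F)\alpha_{\mathbb L}(F)^2\,\mathbb E\zeta_F^2=1-G_{\mathbb T}(0,\vartheta0).$$
We also have $\sum_Fz(F)\alpha_{\mathbb L}(F)^2\le1$, and $(\mathbb E\zeta_F)^2\ge2\mathbb E\zeta_F-1\ge2\mathbb E\zeta_F^2-1$. Hence
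$$\mathbf Z_{\mathbb T}^{\emptyset,\emptyset}[0\not\leftrightarrow\mathbb H]=\sum_Fz(F)\alpha_{\mathbb L}(F)^2(\mathbb E\zeta_F)^2\ge1-2G_{\mathbb T}(0,2me_1).$$

A union bound over the $2d$ faces of $\Lambda_m$ gives
$$\mathbf Z_{\mathbb T}^{\emptyset,\emptyset}[\mathcal C(0)\subset\Lambda_m]\ge1-4d\,G_{\mathbb T}(0,2me_1).$$
By (2.6) and (2.7), the probability on the left can only increase when $\mathbb T$ is replaced by its subgraph $D\supset\Lambda_m$. Letting the period tend to infinity finishes the proof. ∎

## References

[1] M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models I, II. *Comm. Math. Phys.* 86 (1982).

[2] M. Aizenman, D. Barsky, R. Fernández, The phase transition in a general class of Ising-type models is sharp. *J. Stat. Phys.* 47 (1987).

[3] M. Aizenman, H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. *Ann. of Math.* 194 (2021).

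[4] M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization. *Comm. Math. Phys.* 334 (2015).

[5] M. Aizenman, H. Duminil-Copin, V. Tassion, S. Warzel, Emergent planarity in two-dimensional Ising models with finite-range interactions. *Invent. Math.* 216 (2019).

[6] F. Camia, J. Jiang, C. M. Newman, Monotonicity of Ursell functions in the Ising model. *Comm. Math. Phys.* 401 (2023).

[7] H. Duminil-Copin, 100 years of the (critical) Ising model on the hypercubic lattice. *Proc. ICM 2022*, Vol. 1.

[8] H. Duminil-Copin, R. Panis, New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. *Comm. Math. Phys.* 406 (2025).

[9] R. Eldan, Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. *Probab. Theory Related Fields* 176 (2020).

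[10] D. van Engelenburg, C. Garban, R. Panis, F. Severo, One-arm exponents of the high-dimensional Ising model. Preprint (2025).

[11] J. Fröhlich, On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\ge4$ dimensions. *Nuclear Phys. B* 200 (1982).

[12] R. B. Griffiths, C. A. Hurst, S. Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field. *J. Math. Phys.* 11 (1970).

[13] U. T. Hansen, J. Jiang, F. R. Klausen, A general coupling for Ising models and beyond. *Electron. J. Probab.* 31 (2026), no. 117.

[14] A. Messager, S. Miracle-Solé, Correlation functions and boundary conditions in the Ising ferromagnet. *J. Stat. Phys.* 17 (1977).

[15] A. Montanari, Estimating random variables from random sparse observations. *Eur. Trans. Telecommun.* 19 (2008).

[16] P. Mörters, Y. Peres, *Brownian Motion*. Cambridge University Press (2010).

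[17] C. M. Newman, Inequalities for Ising models and field theories which obey the Lee–Yang theorem. *Comm. Math. Phys.* 41 (1975).

[18] L. D. Pitt, A Markov property for Gaussian processes with a multidimensional parameter. *Arch. Rational Mech. Anal.* 43 (1971).

[19] J. Rauch, M. Taylor, Potential and scattering theory on wildly perturbed domains. *J. Funct. Anal.* 18 (1975).

[20] A. Sakai, Lace expansion for the Ising model. *Comm. Math. Phys.* 272 (2007).

[21] B. Simon, Correlation inequalities and the decay of correlations in ferromagnets. *Comm. Math. Phys.* 77 (1980).

[22] K. G. Wilson, M. E. Fisher, Critical exponents in 3.99 dimensions. *Phys. Rev. Lett.* 28 (1972).

[23] *Polynomial one-arm decay for the critical Ising model in dimension three*. Preprint, arXiv:2612.12311 (2026).
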